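\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arcosh}{arcosh}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Exact Lieb--Robinson bound for\\[2mm] $\mathfrak{o}_N$-invariant and other integrable chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
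\end{center}

\begin{abstract}
The commutator of two observables separated by a distance $x$ and a time $t$ is studied in the operator norm, for spin chains defined by a unitary solution of the Yang--Baxter equation. If the $R$-matrix is regular in a strip of half-width $d$, the commutator decays outside the cone $x=\pi t/d$ at least as fast as the Bessel function $J_x(\pi t/d)$, up to a polynomial factor. A matching lower bound is proved for the $\mathfrak{o}_N$-, $\mathfrak{sp}_{2n}$- and $\mathfrak{sl}_N$-invariant chains, including the Heisenberg chain and its integrable versions of any spin. For these interacting models this gives the exact light cone and the exact decay rate along every ray outside it.
\end{abstract}

\section{Introduction}

A principal purpose of the algebraic Bethe ansatz is to find how correlations in an integrable model depend on space and time. For the $\mathfrak{o}_{2n+1}$-invariant $R$-matrix of \cite{ZZ,Resh}, Liashyk and Pakuliak \cite{LP} constructed off-shell Bethe vectors and computed the action of the monodromy matrix on them. Scalar products and norms followed in \cite{LPR1}, and the other classical series in \cite{LPR2}. To extract behavior at large distance and time from such formulas, one still has to sum over exponentially many intermediate states.

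In this paper we solve one problem of this kind without such a summation. The norm $\|[A(t),B]\|$ measures the largest response of an observable $A$ to a perturbation $B$ over all states of the chain. Lieb and Robinson \cite{LR} proved that it is exponentially small outside a cone. We show that for a large class of integrable chains its maximum over observables at distance $x\ge vt$ equals
\begin{equation}\label{intro}
\exp\Big(-x\arcosh\frac{x}{vt}+\sqrt{x^2-v^2t^2}\Big)
\end{equation}
up to a polynomial factor. Here $v=\pi/d$, and $d$ is the distance from the real axis to the nearest pole of the $R$-matrix. The upper bound needs no Lie symmetry, crossing relation or reference state.

General Lieb--Robinson bounds have been improved many times, notably in \cite{WH}; see \cite{CLY} for a review. They are derived by repeated use of the triangle inequality and do not give the true decay rate. Precise results are available for chains that reduce to free particles, see for example \cite{DLY}. For interacting integrable chains, the quasiparticle picture predicts a spreading velocity that depends on the state \cite{BEL}, and a diffusively broadened front in thermal states \cite{GHKV}. Decay rates along rays were studied, also by physical arguments, in \cite{KHN}. We know of no interacting Hamiltonian chain for which the rate in the operator norm had been determined.

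Our method replaces the evolution operator by a product of about $x$ transfer matrices whose spectral parameters form complex conjugate pairs. This product has a strict light cone, and the error can be made as small as \eqref{intro}. Several ingredients come from earlier work. Transfer matrices were used as discrete time evolutions in \cite{DdV}. The scalar product twisted by an $R$-matrix, which makes conjugate inhomogeneities Hermitian, appears in \cite{MTV}. Quasi-local charges were obtained from an inversion identity in \cite{IMP}, in the Hilbert--Schmidt norm. The estimate we need in the operator norm is a form of the forgetfulness property of \cite{KW}. Truncation of the generating series of Bessel functions is familiar from quantum signal processing \cite{LC}. The lower bound uses the fusion hierarchy and zero-free strips in the manner of \cite{KP}; the absence of zeros is proved here.

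Section~\ref{models} describes the models. Section~\ref{main} states the main theorem and derives it from three propositions. These are proved in section~\ref{proofs}.

\section{Unitary $R$-matrices and integrable chains}\label{models}

Let $V$ be a Hilbert space of finite dimension $D$, and let $\PP$ be the permutation of $V\otimes V$.

\begin{Def}
A meromorphic function $R$ on $\mathbb{C}$ with values in $\End(V\otimes V)$ is a {\it unitary $R$-matrix of width $d>0$} if it is holomorphic for $|\im u|<d$, is bounded in every narrower strip, and satisfies
\begin{gather}
R_{12}(u-u')R_{13}(u)R_{23}(u')=R_{23}(u')R_{13}(u)R_{12}(u-u'),\label{YB}\\
\check R(0)=1,\qquad \check R(-u)=\check R(u)^{-1}=\check R(\bar u)^*,\qquad\text{where }\check R=\PP R.\label{uni}
\end{gather}
\end{Def}

The operator $h=i\check R'(0)$ is Hermitian. It defines the Hamiltonian $H=\sum_{j\in\mathbb{Z}}h_{j,j+1}$ and the evolution $A(t)=e^{itH}Ae^{-itH}$ of local observables. The latter is a norm limit of evolutions in finite volume, and does not depend on bounded boundary terms \cite{LR}. For an integer $x\ge1$ we set
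\begin{equation}
\cC(x,t)=\sup\|[A(t),B]\|,
\end{equation}
where $A$ and $B$ run over local observables of norm at most $1$, supported in $[x,\infty)$ and $(-\infty,0]$ respectively. This function is non-increasing in $x$.

\subsection{$\mathfrak{o}_N$-invariant chain and other examples}\label{examples}

Put $\langle l\rangle=(l+iu)/(l-iu)$, and let $V_m$ be the representation of $SU(2)$ of spin $m/2$. The $R$-matrix on $V_m\otimes V_m$ is given by \cite{KRS}
\begin{equation}\label{spinm}
\check R(u)=\prod_{l=J+1}^m\langle l\rangle\quad\text{on the component of spin }J=0,\dots,m.
\end{equation}
It has width $1$. For $m=1$ it gives the Heisenberg chain $h=\PP-1$, and for $m>1$ the Takhtajan--Babujian chains.

\begin{Def}
A unitary $R$-matrix of width $d$ {\it has an $\mathfrak{sl}_2$ sector} if for some $m\ge1$ there is an isometric embedding $V_m\subset V$ such that $\check R(du)$ preserves $V_m\otimes V_m$ and acts there by \eqref{spinm}.
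\end{Def}

The $\mathfrak{o}_N$-invariant $R$-matrix, with the constant $c$ of \cite{LP} equal to $i$, is
\begin{equation}\label{oN}
R(u)=\frac{u}{u+i}\Big(1+\frac{i\PP}{u}-\frac{i\mathbf{Q}}{u+i\kappa}\Big),\qquad
h=\PP-\frac{\mathbf{Q}}{\kappa}-1,\qquad \kappa=\frac N2-1,
\end{equation}
where $\mathbf{Q}/N$ is the orthogonal projector onto the invariant vector of $\mathbb{C}^N\otimes\mathbb{C}^N$. The eigenvalues of $\check R$ are $1$, $\langle1\rangle$ and $\langle1\rangle\langle\kappa\rangle$. For $N\ge4$ we have $d=1$, and an isotropic plane is an $\mathfrak{sl}_2$ sector with $m=1$, because $\mathbf{Q}$ vanishes on its tensor square. For $N=3$ we have $d=1/2$, and $\check R(u/2)$ is \eqref{spinm} with $m=2$.

For the vector representation of $\mathfrak{sp}_{2n}$, $n\ge2$, the eigenvalues are $1$, $\langle1\rangle$ and $\langle n+1\rangle$ \cite{Resh}. Again $d=1$ and an isotropic plane is a sector. For $\mathfrak{sl}_N$ and $V=S^m\mathbb{C}^N$, formula \eqref{spinm} holds on the component with Young diagram $(m+J,m-J)$ \cite{KRS}. So $d=1$ and $S^m\mathbb{C}^2$ is a sector.

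\section{Commutator of distant observables}\label{main}

Set $v=\pi/d$ and
\begin{equation}\label{rate}
I(x,t)=\begin{cases}x\arcosh\dfrac{x}{vt}-\sqrt{x^2-v^2t^2},&x\ge vt,\\[2mm]0,&x\le vt.\end{cases}
\end{equation}

\begin{thm}\label{mainthm}
Let $R$ be a unitary $R$-matrix of width $d$. There is a constant $p$ such that for all integers $x\ge1$ and all $t\ge1/v$
\begin{equation}\label{upper}
\cC(x,t)\le(x+vt)^{p}\,e^{-I(x,t)}.
\end{equation}
If $R$ has an $\mathfrak{sl}_2$ sector, then also
\begin{equation}\label{lower}
\cC(x,t)\ge(x+vt)^{-p}\,e^{-I(x,t)}.
\end{equation}
In particular, both bounds hold for all the chains of section~\ref{examples}, with $v=2\pi$ for \eqref{oN} at $N=3$ and $v=\pi$ in the other cases.
\end{thm}

\begin{cor}\label{cone}
Suppose that $R$ has an $\mathfrak{sl}_2$ sector. Then
\begin{align*}
\lim_{t\to\infty}\frac1t\log\cC(\lceil ut\rceil,t)&=-u\arcosh\frac uv+\sqrt{u^2-v^2}&&\text{for }u\ge v,\\
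\liminf_{t\to\infty}\cC(\lceil ut\rceil,t)&\ge e^{-2}\big(e-e^{u/v}\big)>0&&\text{for }0<u<v.
\end{align*}
\end{cor}

\begin{rem}
The function $e^{-I(x,t)}$ is the exponential factor in the Debye asymptotics of $J_x(vt)$, the propagator of a free lattice particle of maximal velocity $v$. For the Heisenberg chain, $v$ is the spin wave velocity of \cite{dCP}. For \eqref{oN} with $N\ge5$, it exceeds both the maximal one-magnon velocity $2$ and the Bethe ansatz value $\pi/\kappa$ of the sound velocity.
\end{rem}

\begin{rem}
For $0<s\ll t$ one has $I(vt+s,t)\sim\frac{2\sqrt2}{3}s^{3/2}(vt)^{-1/2}$. So the commutator tends to zero already at a distance $Ct^{1/3}(\log t)^{2/3}$ from the cone, for a suitable constant $C$.
\end{rem}

\subsection{Method of conjugate pairs}

After rescaling $u$ and $t$ we may assume $d=1$ and $v=\pi$. The letters $C,c,p$ denote positive constants that depend only on $R$ and may change from line to line. We identify the strip $|\im w|<1/2$ with the unit disc by
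\[
\zeta=\tanh(\pi w/2).
\]

For real $\eta$ with $|\eta|<1/2$, the matrix $\check R(2i\eta)$ is Hermitian and invertible by \eqref{uni}. It equals $1$ at $\eta=0$, so it is positive definite. A {\it block} of even size $M$ is a list of parameters
\begin{equation}\label{block}
w_{2\nu-1}=z_\nu+i\eta_\nu,\quad w_{2\nu}=z_\nu-i\eta_\nu,\qquad z_\nu\in\mathbb{R},\quad0<\eta_\nu<\tfrac12,\quad 1\le\nu\le \tfrac M2,
\end{equation}
together with the space $W=V^{\otimes M}$. We give $W$ the scalar product with Gram matrix $\bigotimes_\nu\check R(2i\eta_\nu)$. Norms and adjoints refer to this scalar product. We also put
\begin{equation}\label{blaschke}
\rho=e^{-1/M},\qquad\zeta_\nu=\tanh\frac{\pi w_\nu}2,\qquad b(\zeta)=\prod_{\nu=1}^M\frac{\zeta-\zeta_\nu}{1-\zeta_\nu\zeta}.
\end{equation}
The set $\{\zeta_\nu\}$ is closed under conjugation, so $b$ is a Blaschke product.

We treat a block as one site of a chain. With an auxiliary space $V_a\cong V$, the Lax operators of an ordinary site $j$ and of the block are
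\[
\cL_j(w)=R_{aj}(w),\qquad\cL_W(w)=R_{aM}(w-w_M)\cdots R_{a1}(w-w_1).
\]
Any product $T(w)$ of Lax operators at distinct sites is holomorphic for $|\im w|<1/2$ and satisfies
\begin{equation}\label{RTT}
\check R_{ab}(w-w')T_a(w)T_b(w')=T_a(w')T_b(w)\check R_{ab}(w-w'),\qquad T(\bar w)^*=T(w)^{-1}.
\end{equation}
For the block, the second relation is checked pair by pair. It follows from $w_2=\bar w_1$ and the following form of \eqref{YB}:
\begin{equation}\label{pair}
\check R_{12}(w_1-w_2)R_{a2}(w-w_2)R_{a1}(w-w_1)=R_{a2}(w-w_1)R_{a1}(w-w_2)\check R_{12}(w_1-w_2).
\end{equation}

Let $\tr$ be the trace over the auxiliary space and $\Pi X=X-D^{-1}\tr X$. Define
\[
K_T(w)X=\Pi\big(T(w)XT(w)^{-1}\big).
\]
Here $X$ acts in the auxiliary space, and possibly at sites that do not occur in $T$. Conjugation by $T$ fixes $(1-\Pi)X$, so $K_{T_2T_1}=K_{T_2}K_{T_1}$. We write $K_j$ for $K_{\cL_j}$.

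Consider a ring made of $L$ ordinary sites and one block. Let $T(w)$ be its monodromy matrix, with later sites standing further to the left. The transfer matrices $\cT(w)=\tr T(w)$ commute by \eqref{RTT}. In the next statement $j$ runs over all $L+1$ sites, $j+n$ is the $n$-th successor of $j$, and $r_j=\cL_j'\cL_j^{-1}$. The symbol $o(1)$ refers to the operator norm as $L\to\infty$ with the block fixed.

\begin{prop}\label{local}
For large $L$ the matrix $\cT(w)$ is invertible on the disc $|\zeta|\le\rho$. Uniformly on this disc, $\cQ=\cT'\cT^{-1}$ satisfies
\begin{equation}\label{Qexp}
\cQ(w)+\cQ(\bar w)^*=o(1),\qquad\cQ(w)=\sum_j\sum_{n=0}^Lq_{j,n}(w)+o(1),
\end{equation}
where $q_{j,0}=D^{-1}\tr r_j$ and, for $n\ge1$,
\begin{equation}\label{qjn}
q_{j,n}=D^{-1}\tr\Big(\cL_{j+n}\,\big(K_{j+n-1}\cdots K_{j+1}\Pi r_j\big)\,\cL_{j+n}^{-1}\Big).
\end{equation}
The term $q_{j,n}$ acts at the sites $j,\dots,j+n$, and $\|q_{j,n}\|\le M^pe^{-n/2M}\|r_j\|$.
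\end{prop}

The second proposition chooses the block. Put
\begin{equation}\label{fdef}
\tau=\frac{\pi t}{2}\ge\frac12,\qquad f(\zeta)=\zeta^Me^{\tau(1/\zeta-\zeta)},\qquad\eps=e^{-I(M,t)}.
\end{equation}
For $M>2\tau$ write $M=2\tau\cosh\chi$, $\zeta_*=e^{-\chi}$ and $\sigma=M\tanh\chi$. Then $I(M,t)=M(\chi-\tanh\chi)$ and
\begin{equation}\label{circle}
f(\zeta_*e^{i\theta})=\eps\exp\big(-\sigma(1-\cos\theta)+iM(\theta-\sin\theta)\big).
\end{equation}

\begin{prop}\label{approx}
There is a constant $p_0>0$ with the following property. If $M\ge2$ is even and $\eps\le M^{-p_0}$, then there is a block of size $M$ with all $|\zeta_\nu|<\rho$ such that
\begin{equation}\label{ell}
\ell(\zeta)=\log\frac{f(\zeta)}{b(\zeta)}=\sum_{k\ge1}\ell_k(\zeta^{-k}-\zeta^k),\qquad\ell_k=\tau\delta_{k,1}+\frac1k\sum_{\nu=1}^M\zeta_\nu^k,
\end{equation}
satisfies $|\ell|\le M^p\eps$ on the circle $|\zeta|=\rho$.
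\end{prop}

The third proposition is needed only for the lower bound and concerns the $R$-matrix \eqref{spinm}. The space $\End V_m$ is a sum of components of spins $s=0,\dots,m$. Let $\Omega_s=\sum e\otimes e$, where $e$ runs over a Hermitian orthonormal basis of the component $s$. By $SU(2)$ invariance there are rational functions $\lambda_s$ and $\mu_s$ such that
\begin{equation}\label{lamu}
R'(w)R(w)^{-1}=\sum_{s=0}^m\lambda_s(w)\Omega_s,\qquad D^{-1}\tr\big(R_{aj}(w)X_aR_{aj}(w)^{-1}\big)=\mu_s(w)X_j
\end{equation}
for $X$ of spin $s$. Their poles lie among $\pm i,\dots,\pm im$. Similarly, let $\omega$ be the expectation in a singlet vector of $W$. Then $\omega(K_W(w)X)=Y_s(w)X$ for $X$ of spin $s\ge1$, with scalar functions $Y_s$.

\begin{prop}\label{singlet}
{\rm(a)} For every block there is a singlet vector such that $Y_s=b\,g_s$, where the functions $g_s$ are holomorphic in the unit disc and satisfy
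\[
|g_s|\le1,\qquad\Big|\sum_{s=1}^m(2s+1)g_s\Big|\ge1.
\]
{\rm(b)} For $1\le s\le m$ the functions $\lambda_s$ and $\mu_s$ have no real zeros.
\end{prop}

\subsection{Factorization of the evolution and the upper bound}

Take the block of proposition~\ref{approx}. Place it between the ordinary sites $L$ and $1$, so that $T=\cL_L\cdots\cL_1\cL_W$. We use the transfer matrix at $w=0$ and at $w=w_\nu$.

Since $R(0)=\PP$, the operator $\cT(0)$ is unitary, and conjugation by it moves an observable from the site $j$ to $j+1$ for $1\le j<L$. For the same reason $K_j(0)=0$ at ordinary sites. Formula \eqref{qjn} gives $q_{j,0}(0)+q_{j,1}(0)=-ih_{j,j+1}$ for $1\le j<L$. Hence
\begin{equation}\label{HL}
i\cQ(0)=H_L+o(1),\qquad H_L=\sum_{j=1}^{L-1}h_{j,j+1}+h_W.
\end{equation}
The term $h_W$ acts on the block and its two neighbors. It does not depend on $L$ and is Hermitian by \eqref{Qexp}.

Let $S_j=R_{1j}(w_1)\cdots R_{Mj}(w_M)$, where the first indices label the factors of $W$. This is the inverse of $\cL_W(0)$ with the site $j$ as auxiliary space, so it is unitary. We have
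\begin{equation}\label{yang}
S_j\,\cL_j\cL_W=\cL_W\cL_j\,S_j,\qquad\prod_{\nu=1}^M\cT(w_\nu)=S:=S_L\cdots S_1.
\end{equation}
The first equality follows from \eqref{YB}. The second is a version of the construction in \cite{Yang}. To prove it, write the product as a trace over a copy $W'$ of $W$. The factors that couple $W'$ to $W$ are $R_{\mu'\nu}(w_\mu-w_\nu)$, and they can be ordered by decreasing $\nu-\mu$. Those with $\mu=\nu$ give the permutation of $W'$ and $W$. The remaining ones cancel in pairs across this permutation, because $R_{12}(u)R_{21}(-u)=1$. The trace then gives $S$.

Expand $\cQ(w)\,dw=\sum_{k\ge1}\cQ_k\zeta^{k-1}d\zeta$, so that $\tau\cQ_1=t\cQ(0)$. All these operators commute, and
\[
\cT(w_\nu)=\cT(0)\exp\sum_{k\ge1}\frac{\zeta_\nu^k}{k}\cQ_k.
\]
Together with \eqref{ell} and \eqref{yang}, this gives the factorization on which the proof rests:
\begin{equation}\label{factor}
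e^{-t\cQ(0)}=S\,e^{-E}\,\cT(0)^{-M},\qquad E=\sum_{k\ge1}\ell_k\cQ_k=\frac1{2\pi i}\oint_{|\zeta|=\rho}\ell\,\cQ\,dw.
\end{equation}
The left side is $e^{itH_L}+o(1)$. The numbers $\ell_k$ are real, so $E+E^*=o(1)$.

Let $y=\lfloor L/2\rfloor$. Let $B$ and $A$ be one-site observables of norm at most $1$ at the sites $y$ and $y+x$, where $x>M$. The operator $A'=\cT(0)^{-M}A\cT(0)^M$ is a copy of $A$ at the site $y+x-M>y$. By \eqref{factor},
\begin{equation}\label{limit}
\|[A(t),B]\|=\big\|[Se^{-E}A'e^ES^{-1},B]\big\|+o(1).
\end{equation}

Now insert \eqref{Qexp} into $E$. At ordinary sites $\|r_j\|\le C$. At most $n+1$ terms of length $n$ contain a given site, and at most $n+n'+1$ terms of length $n'$ overlap each of them. The terms that start at the block contribute $o(1)$, since the block is far from $A'$. The contour has length at most $CM$ in the variable $w$. Therefore
\begin{equation}\label{comm}
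\|[E,A']\|\le M^p\eps+o(1),\qquad\|[E,[E,A']]\|\le M^p\eps^2+o(1).
\end{equation}

Write $S=S_>S_\le$ with $S_\le=S_y\cdots S_1$. Then $S_>$ commutes with $B$, and $S_\le$ commutes with $A'$. Put $\tilde E=S_\le ES_\le^{-1}$. Apply Taylor's formula to $e^{-E}A'e^E$ in \eqref{limit}. The term of order zero drops out, since $[A',B]=0$, and we obtain
\begin{equation}\label{first}
\Big|\,\|[A(t),B]\|-\|[[\tilde E,A'],B]\|\,\Big|\le M^p\eps^2+o(1).
\end{equation}
As $\|[\tilde E,A']\|=\|[E,A']\|$, it follows that $\|[A(t),B]\|\le M^p\eps$.

Let $\cC_1(x,t)$ be the supremum of the commutator over one-site observables at distance $x$. Choose the even number $M\in\{x-2,x-1\}$, and note that
\begin{equation}\label{dI}
0\le\partial_xI(x,t)\le\log2x\qquad(x\ge1,\ vt\ge1).
\end{equation}
We get $\cC_1(x,t)\le(x+vt)^pe^{-I(x,t)}$. If $x\le2$ or $\eps>M^{-p_0}$, this inequality follows instead from $\cC_1\le2$.

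It remains to pass to arbitrary supports. If $A$ is supported in a finite set, averaging over the unitaries $U_j$ at each site of this set gives
\[
\|[A,Z]\|\le2\|A\|\sum_j\sup_{U_j}\|[U_j,Z]\|
\]
for any $Z$. Using this twice, we find $\cC(x,t)\le4\sum_{x'\ge x}x'\,\cC_1(x',t)$. The function $I$ is non-decreasing in $x'$, and $\partial_{x'}I>1$ for $x'\ge2vt$. This proves \eqref{upper}. \qed

\subsection{The lower bound}

The Hamiltonian preserves the tensor powers of an $\mathfrak{sl}_2$ sector, and operators on $V_m$ extend by zero to $V$. So it suffices to treat the $R$-matrix \eqref{spinm}.

We use \eqref{first} with $x=M+1$. By \eqref{yang}, the operator $\tilde E$ is given by \eqref{factor} for the ring in which the block stands between the sites $y$ and $y+1$. These are exactly the sites of $B$ and $A'$.

Apply to $[[\tilde E,A'],B]$ the state $\omega$ of proposition~\ref{singlet} on the block, and the normalized trace at all ordinary sites other than $y$ and $y+1$. This does not increase the norm, and it commutes with the two commutators.

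For $n\ge1$, the partial trace of $q_{j,n}$ over an ordinary end site vanishes. At the last site this follows from $\tr\Pi=0$. At the first site it holds because the trace of $r_j$ over the site $j$ is a scalar, by Schur's lemma. The terms that go around the whole ring are $o(1)$. Thus only one term involving both $y$ and $y+1$ survives: it starts at $y$, crosses the block and ends at $y+1$. By \eqref{qjn} and \eqref{lamu}, it becomes $\sum_{s\ge1}\lambda_sY_s\mu_s\Omega_s$.

The expression $\sup_{A',B}\|[[Z,A'],B]\|$ is a norm on the span of $\Omega_1,\dots,\Omega_m$. We conclude that
\begin{equation}\label{cs}
\cC(M+1,t)\ge c\max_s|c_s|-M^p\eps^2,\qquad c_s=\frac1{2\pi i}\oint_{|\zeta|=\rho}\ell\,b\,g_s\lambda_s\mu_s\,dw.
\end{equation}

Assume from now on that
\begin{equation}\label{regime}
M\ge M_0,\qquad I(M,t)\ge p_1\log M,
\end{equation}
with sufficiently large constants $M_0$ and $p_1$. On the contour $\ell b=f-b+O(M^p\eps^2)$, and the term $b$ integrates to zero. Moving the contour to $|\zeta|=\zeta_*$, we find
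\begin{equation}\label{saddle}
c_s=\frac1{2\pi}\int_{-\pi}^\pi(fa_s)(\zeta_*e^{i\theta})\,d\theta+O(M^p\eps^2),\qquad a_s=\frac{2\zeta}{\pi(1-\zeta^2)}\,g_s\lambda_s\mu_s.
\end{equation}

By proposition~\ref{singlet}(a) we can choose $s$ with $|g_s(\zeta_*)|\ge1/(m(m+2))$. We have $\zeta_*\ge\tau/M\ge1/(2M)$ and $\chi\ge I(M,t)/M\ge1/M$. So the real number $w(\zeta_*)$ is $O(\log M)$, and proposition~\ref{singlet}(b) gives $|a_s(\zeta_*)|\ge M^{-p}$. Moreover,
\begin{equation}\label{slow}
\Big|\frac{a_s(\zeta_*e^{i\theta})}{a_s(\zeta_*)}-1\Big|\le C\delta(1+\delta)^p,\qquad\delta=\frac{|\theta|}{1-\zeta_*}.
\end{equation}
It is enough to check this for each factor of $a_s$. For the first factor it is immediate, and for $g_s$ it follows from the Schwarz--Pick lemma. For $\lambda_s\mu_s$ it follows from $|w(\zeta_*e^{i\theta})-w(\zeta_*)|\le\delta$, since this is a fixed rational function with no real zeros and no poles in $|\im w|<1$.

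Put $\beta=M\tanh^3\chi\le\sigma$. If $\chi\le1$ then $\beta\ge cI(M,t)$, and otherwise $\beta\ge cM$. So $\beta$ is large by \eqref{regime}. Substitute $\theta=\xi/\sqrt\sigma$ in \eqref{circle} and \eqref{slow}. Then
\[
\sigma(1-\cos\theta)\ge\frac{2\xi^2}{\pi^2},\qquad M|\theta-\sin\theta|\le\frac{|\xi|^3}{6\sqrt\beta},\qquad\delta\le\frac{2|\xi|}{\sqrt\beta}.
\]
Hence the first term of \eqref{saddle} equals $\eps\,a_s(\zeta_*)(2\pi\sigma)^{-1/2}(1+O(\beta^{-1/2}))$. For large $p_1$ it dominates the errors of order $\eps^2$. Thus $\cC(M+1,t)\ge M^{-p}\eps$ whenever \eqref{regime} holds.

Given $x$ and $t$, take the least even $M\ge x$ that satisfies \eqref{regime}. Then $M\le C(x+vt)$. By minimality and \eqref{dI}, $I(M,t)\le I(x,t)+C\log M$. Since $\cC(x,t)\ge\cC(M+1,t)$, this proves \eqref{lower}. \qed

\subsection{Inside the light cone}

The first statement of corollary~\ref{cone} is immediate from the theorem. For the second, let $\mathbb{E}_y$ be the normalized trace over all sites to the left of $y$. If $A$ is supported in $[y,\infty)$, averaging over unitaries gives $\|(1-\mathbb{E}_{y-x})A(t)\|\le\cC(x,t)\|A\|$.

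Put $x_0=\lceil ut\rceil$ and $x_k=\lceil2kvt\rceil$ for $k\ge1$. Then $A(t)=\sum_{k\ge0}A_k$, where
\[
A_0=\mathbb{E}_{y-x_0}A(t),\qquad A_k=\mathbb{E}_{y-x_k}(1-\mathbb{E}_{y-x_{k-1}})A(t).
\]
The term $A_k$ is supported in $[y-x_k,\infty)$. Also $\|A_0\|\le\|A\|$ and $\|A_k\|\le\cC(x_{k-1},t)\|A\|$ for $k\ge1$. Iterate this decomposition $n$ times. Only terms whose support has moved by at least $x$ contribute to $\cC(x,nt)$, so
\[
\cC(x,nt)\le2e^{-x/vt}\,\Theta^n,\qquad\Theta=e^{x_0/vt}+\sum_{k\ge1}\cC(x_{k-1},t)\,e^{x_k/vt}.
\]
Take $x=\lfloor nvt\rfloor$ and let $n\to\infty$. By \eqref{lower}, $\Theta\ge e$. By \eqref{upper}, the sum over $k\ge2$ tends to zero as $t\to\infty$. Therefore $e^{u/v}+e^2\liminf\cC(x_0,t)\ge e$. \qed

\section{Transfer matrices with conjugate inhomogeneities}\label{proofs}

\subsection{Proof of proposition~\ref{local}}

For non-real $w$ the product $\|T(w)\|\,\|T(w)^{-1}\|$ may grow exponentially with the number of sites. The next lemma shows that conjugation of auxiliary operators stays bounded nevertheless.

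\begin{lemma}\label{key}
Let $T$ be a product of Lax operators of ordinary sites and blocks. Let $X$ act in the auxiliary space and at sites that do not occur in $T$. If $\eta=\im w$ satisfies $|\eta|<1/2$, then
\[
\|T(w)XT(w)^{-1}\|\le\varkappa(\eta)\|X\|,\qquad\varkappa(\eta)=\|\check R(2i\eta)\|\,\|\check R(-2i\eta)\|.
\]
\end{lemma}

\begin{proof}
Take a second auxiliary space $V_b$. Put $Z=T_a(w)T_b(\bar w)$ and $G=\check R_{ab}(2i\eta)>0$. By \eqref{RTT}, $Z^*=(T_a(\bar w)T_b(w))^{-1}$ and $Z^*GZ=G$. So $G^{1/2}ZG^{-1/2}$ is unitary, and $\|Z\|\|Z^{-1}\|\le\varkappa(\eta)$. Since $T_b$ commutes with $X_a$, we have $T_aX_aT_a^{-1}=ZX_aZ^{-1}$.
\end{proof}

On the disc $|\zeta|\le\sqrt\rho$ we have $|\im w|\le\frac2\pi\arctan\sqrt\rho\le\frac12-\frac cM$. As $R$ is meromorphic, $\varkappa\le M^p$ there. Suppose that $T$ contains $n$ ordinary sites. Then $K_T$ is a product in which $n$ factors vanish at $\zeta=0$. The Schwarz lemma gives
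\begin{equation}\label{decay}
\|K_T(w)X\|\le M^p\big(|\zeta|/\sqrt\rho\big)^n\|X\|,\qquad|\zeta|\le\sqrt\rho.
\end{equation}
For $|\zeta|\le\rho$ this and lemma~\ref{key} yield the bound on $q_{j,n}$.

Now let $T$ be the monodromy matrix of the ring, and put $\bar\cT(w)=\tr T(w)^{-1}=\cT(\bar w)^*$. Let $\Tr$ denote the trace of a linear map on $\End V_a$ whose matrix entries are operators on the chain. Evaluation on matrix units gives
\[
\cT\bar\cT=\Tr(X\mapsto TXT^{-1}),\qquad\cT'\bar\cT=\Tr(X\mapsto T'XT^{-1}).
\]
The projector $1-\Pi$ has rank one, so any such map $\Psi$ satisfies
\begin{equation}\label{rank}
\Tr\Psi=D^{-1}\tr\Psi(1)+\Tr\Pi\Psi.
\end{equation}
In particular,
\begin{equation}\label{inversion}
\cT\bar\cT=1+Y,\qquad Y=\Tr K_T.
\end{equation}
By \eqref{decay} and Cauchy's estimate, $Y$ and $Y'$ are exponentially small in $L$ on $|\zeta|\le\rho$. So $\cT$ is invertible and $\cQ=\cT'\bar\cT(1+Y)^{-1}$.

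Expand $T'$ by the Leibniz rule. Each term of $\cT'\bar\cT$ is the trace of a product of one-site maps. Entries at different sites commute, so the factors may be permuted cyclically. The term in which $\cL_j$ is differentiated becomes
\[
\Tr\big(X\mapsto T_{(j)}\,r_j\cL_jX\cL_j^{-1}\,T_{(j)}^{-1}\big),\qquad T_{(j)}=\cL_{j+L}\cdots\cL_{j+1}.
\]
By \eqref{rank} and \eqref{decay}, it equals $D^{-1}\tr(T_{(j)}r_jT_{(j)}^{-1})$ up to an exponentially small error. Insert the Lax operators of $T_{(j)}$ one at a time. The $n$-th one changes this expression by $q_{j,n}$, so the expression is $\sum_{n=0}^Lq_{j,n}$. The sum over $j$ has norm $O(L)$, and the second formula of \eqref{Qexp} follows. The first one follows from
\[
(\cT'\bar\cT)(w)+(\cT'\bar\cT)(\bar w)^*=\cT'\bar\cT+\cT\bar\cT'=Y'(w).
\]
This proves the proposition. \qed

\subsection{Proof of proposition~\ref{approx}}

Write $f=\sum_{k\in\mathbb{Z}}f_k\zeta^k=f_++f_-$, where $f_+$ contains the powers $k\ge0$. By \eqref{circle}, the function $\theta\mapsto f(\zeta_*e^{i\theta})$ is bounded by $\eps$, and its derivative by $3M\eps$. The Parseval identity and the Cauchy--Schwarz inequality give
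\[
\gamma:=\sum_k|f_k|\zeta_*^k\le CM\eps.
\]
Thus $|f_+|\le\gamma$ for $|\zeta|\le\zeta_*$, and $|f_-|\le\gamma$ for $|\zeta|\ge\zeta_*$.

Consider the entire function $F=f_++2\gamma=f-f_-+2\gamma$. Since $M$ is even, $f$ is positive at real $\zeta\ne0$. Hence $F>0$ on $[-1,1]$.

For large $p_0$ we have $\chi\ge I(M,t)/M\ge2/M$, that is, $\zeta_*\le\rho^2$. On the annulus $\rho^2\le|\zeta|\le\rho^{-2}$ we have $|F-f|\le3\gamma$, and $|f|\ge e^{-5}$ because $2\tau<M$. So on this annulus
\[
\log(F/f)=\sum_{k\in\mathbb{Z}}\alpha_k\zeta^k,\qquad\alpha_k\in\mathbb{R},\quad|\alpha_k|\le CM\eps\,\rho^{2|k|}.
\]
Define $\ell=\sum_{k\ge1}\alpha_{-k}(\zeta^k-\zeta^{-k})$. Then $|\ell|\le CM^2\eps$ on $|\zeta|=\rho$, and
\[
fe^{-\ell}=F\exp\Big(-\alpha_0-\sum_{k\ge1}(\alpha_k+\alpha_{-k})\zeta^k\Big).
\]
The right side is holomorphic in the closed unit disc. On the unit circle the left side has modulus $1$ and winding number $M$, and it equals $1$ at $\zeta=1$. So it is a Blaschke product of degree $M$.

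Its zeros are those of $F$ in the disc. They lie in $|\zeta|<\rho^2$, none of them is real, and they form conjugate pairs. Hence they define a block with $b=fe^{-\ell}$. The formula for $\ell_k$ follows by expanding the logarithm of \eqref{blaschke}. \qed

\subsection{Proof of proposition~\ref{singlet}}

{\it The bound $|g_s|\le1$.} This holds for any singlet. Apply lemma~\ref{key} to $n$ copies of the block and take the expectation in $\omega^{\otimes n}$. We get $|Y_s(w)|^n\le2\varkappa(\im w)$ for all $n$, so $|Y_s|\le1$. The map $K_W$ is a product of $M$ factors, and the $\nu$-th factor vanishes at $w=w_\nu$. So $g_s=Y_s/b$ is holomorphic, and $|g_s|\le1$ by the maximum principle.

\medskip
{\it Fused transfer matrices.} We recall the facts we need; see \cite{KRS,KR,KNS}. Let $R^{(k)}(u)$ act on the spin $J$ component of $V_k\otimes V_m$ by
\[
\prod_{l=J+1}^{(k+m)/2}\frac{u-il}{u+il}.
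\]
Then $R^{(m)}=R$, and \eqref{YB} holds in $V_k\otimes V_m\otimes V_m$. Below, $\prod_l$ runs over the $\min(k,m)$ values $l=|k-m|/2+1,\dots,(k+m)/2$, all of which are at least $1$. The polynomial $\hat R(u)=R^{(k)}(u)\prod_l(u+il)$ satisfies the crossing relation
\begin{equation}\label{cross}
\hat R_{12}(u)|0\rangle_{23}=(-1)^{\min(k,m)}\hat R_{13}(-u-i)|0\rangle_{23},
\end{equation}
where $|0\rangle$ is the singlet of two equal spins. The same relation holds with the singlet attached to the first factor.

Let $\cL^{(k)}_W$ be the Lax operator of the block with auxiliary space $V_k$. Put
\[
\phi(u)=\prod_{\nu=1}^M(u-w_\nu),\qquad\phi_k^\pm(u)=\prod_l\phi(u\pm il),\qquad\Phi_k=\phi_k^+\phi_k^-.
\]
Define operators $\Lambda_k(u)$ on $W$ by
\begin{equation}\label{Lam}
\Lambda_k(u\pm i/2)=\phi_k^\pm(u)\tr\cL_W^{(k)}(u)^{\pm1}.
\end{equation}
The two signs agree by crossing. The $\Lambda_k$ are polynomials of degree $M\min(k,m)$ with leading coefficient $k+1$, and $\Lambda_0=\Phi_0=1$. They depend polynomially on the $w_\nu$, commute with each other and with $SU(2)$, and satisfy the $T$-system
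\begin{equation}\label{Tsys}
\Lambda_k(u+i/2)\Lambda_k(u-i/2)=\Phi_k(u)+\phi(u)^{\delta_{k,m}}\Lambda_{k-1}(u)\Lambda_{k+1}(u),\qquad k\ge1.
\end{equation}
As in \eqref{pair}, $\cL_W^{(k)}(u)$ is unitary for real $u$. By \eqref{Lam}, the coefficients of $\Lambda_k$ are therefore Hermitian.

\medskip
{\it An eigenvalue without zeros.} Call a joint eigenvalue of the $\Lambda_k$ on the singlet subspace {\it good} if none of its polynomials vanishes in the closed strip $|\im u|\le1/2$. We denote eigenvalues by the same letters as the operators. For a block, the polynomials of a good eigenvalue are real and hence positive on $\mathbb{R}$. Also $\phi>0$ on $\mathbb{R}$. So \eqref{Tsys} gives
\begin{equation}\label{edge}
|\Lambda_k(u\pm i/2)|^2\ge\Phi_k(u)>0,\qquad u\in\mathbb{R}.
\end{equation}

We show that a good eigenvalue exists. Replace $\eta_\nu$ by $(1-\alpha)/2+\alpha\eta_\nu$, and let $\mathcal{G}$ be the set of $\alpha\in[0,1]$ for which there is a good eigenvalue.

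First, $0\in\mathcal{G}$. By \eqref{cross}, at $\alpha=0$ the product of the singlets of the $M/2$ pairs is an eigenvector, with
\[
\Lambda_k(u)=(k+1)\prod_{\nu=1}^{M/2}\prod_l\big((u-z_\nu)^2+l^2\big).
\]

Second, $\mathcal{G}$ is closed. Let points of $\mathcal{G}$ converge to some $\alpha>0$. A subsequence of the normalized eigenvectors converges to a joint eigenvector. Its polynomials have no zeros in the open strip by the Hurwitz theorem, and none on the boundary by \eqref{edge}.

Third, $\mathcal{G}$ is open. The joint spectrum of finitely many commuting matrices varies continuously, and so do the zeros of polynomials with a fixed leading term. It is therefore enough to show that for large $k$, uniformly in $\alpha$, no singlet eigenvalue of $\Lambda_k$ vanishes in the strip.

In this step $M$ and the $z_\nu$ are fixed, and we use the standard norm on $V^{\otimes M}$. Let $\vec S_a$ and $\vec S_\nu$ be the spin operators of $V_k$ and of the $\nu$-th factor of $W$, and put $N_\nu=2\vec S_a\cdot\vec S_\nu/k$. On the component of spin $(k+m)/2-n$ we have $N_\nu=m/2-n+O(1/k)$. Let $|\im u|\le1$, and define $\vartheta\in[-\pi,\pi]$ by
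\[
e^{i\vartheta}=\frac{\operatorname{Re}u-ik/2}{\operatorname{Re}u+ik/2}.
\]
Then, uniformly in $u$ and $\alpha$,
\[
R^{(k)}_{a\nu}(u-w_\nu)=e^{i\vartheta(m/2-N_\nu)}+O(1/k).
\]
The operators $N_\nu$ are bounded, their commutators are $O(1/k)$, and their sum vanishes on singlets. Hence $(k+1)^{-1}\tr\cL_W^{(k)}(u)=e^{i\vartheta mM/2}+O(1/k)$ on singlets. For large $k$ this operator is invertible and $\phi_k^+(u)\ne0$, as required. We conclude that $\mathcal{G}=[0,1]$.

\medskip
{\it End of the proof of (a).} Let $\omega$ be given by an eigenvector with a good eigenvalue at $\alpha=1$. The algebraic identity \eqref{inversion} holds also for $T=\cL_W$. Together with \eqref{Lam} and \eqref{Tsys} it gives
\[
\sum_{s=1}^m(2s+1)Y_s=\omega(\Tr K_W)=\frac{\phi\,\Lambda_{m-1}\Lambda_{m+1}}{\Phi_m}=:\mathcal{Y}.
\]
The function $b/\mathcal{Y}$ is holomorphic and bounded in the closed strip, because $b$ and $\phi$ have the same zeros there and $\mathcal{Y}\to m(m+2)$ at infinity. Comparing linear factors shows that for real $u$
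\[
|\Phi_m(u\pm i/2)|^2=|\phi(u\pm i/2)|^2\,\Phi_{m-1}(u)\Phi_{m+1}(u).
\]
By \eqref{edge}, $|\mathcal{Y}|\ge1=|b|$ on the boundary of the strip. The maximum principle gives $|\mathcal{Y}/b|\ge1$ inside, which completes (a).

\medskip
{\it Proof of (b).} An invariant operator on $V_m\otimes V_m$ is a function of the Casimir operator, whose eigenvalues are $x_J=J(J+1)$, $0\le J\le m$. The $s$-th power of the Casimir operator lies in the span of $\Omega_0,\dots,\Omega_s$. Hence the $\Omega_s$ are the orthogonal polynomials for the weights $2J+1$ at the nodes $x_J$.

Suppose that the divided differences of order $s$ of a real function $F$ on consecutive nodes all have the same strict sign. Then so do all its divided differences of order $s$, which are convex combinations of these. We claim that the coefficient of $\Omega_s$ in $F$ is non-zero. Otherwise, after subtracting a polynomial of degree less than $s$, the function $F$ would be orthogonal to all polynomials of degree at most $s$. It would then vanish identically or change sign at least $s+1$ times. Both cases contradict the assumption.

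Put $F_n(J)=\prod_{l=J}^{J+n}(w^2+l^2)^{-1}$. Then
\begin{equation}\label{diff}
\begin{gathered}
F_n(J+1)-F_n(J)=-(n+1)(2J+n+1)F_{n+1}(J),\\
x_{J+n}-x_J=n(2J+n+1).
\end{gathered}
\end{equation}
The eigenvalue of $-iR'R^{-1}$ is $\sum_{l=J+1}^m2l/(w^2+l^2)$. By \eqref{diff} and induction on $s$, its divided difference on $x_J,\dots,x_{J+s}$ is $(-1)^sF_{s-1}(J+1)/s$. So $\lambda_s(w)\ne0$ for real $w$.

For $\mu_s$, note first that $\mu_s(0)=1$. Let $w\ne0$ be real. Apply the second map of \eqref{lamu} to one factor of the singlet projector $D^{-1}\sum_s(-1)^s\Omega_s$. The result is $D^{-1}\sum_s(-1)^s\mu_s\Omega_s$. By crossing, it is a positive multiple of $R(-w-i)R(-w-i)^*$, whose eigenvalue is
\[
\prod_{l=J+1}^m\frac{w^2+(l+1)^2}{w^2+(l-1)^2}=\frac{F_1(J)}{F_1(m)}.
\]
By \eqref{diff}, the divided difference of $F_1$ on $x_J,\dots,x_{J+s}$ is $(-1)^s(s+1)F_{s+1}(J)$. So $\mu_s(w)\ne0$. \qed

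\section{Conclusion}

The Yang--Baxter equation and unitarity force the commutator of distant observables to obey the bound of a free particle, with a velocity fixed by the nearest pole of the $R$-matrix. For the $\mathfrak{o}_N$-invariant chains, and for every other chain with an $\mathfrak{sl}_2$ sector, this bound is attained up to a polynomial factor.

Two questions remain open. We have not determined the polynomial factor, and hence not the precise shape of the front. Also, the upper bound applies to unitary trigonometric and elliptic $R$-matrices, but we do not claim that it is sharp for them. If the $R$-matrix has a real period, we expect a better bound, obtained by replacing the unit disc with an annulus.

\begin{thebibliography}{99}
\bibitem{ZZ} A.~B.~Zamolodchikov, Al.~B.~Zamolodchikov, Ann. Phys. {\bf120} (1979) 253.
\bibitem{Resh} N.~Yu.~Reshetikhin, Theor. Math. Phys. {\bf63} (1985) 555.
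\bibitem{LP} A.~Liashyk, S.~Z.~Pakuliak, {\it Algebraic Bethe ansatz for $\mathfrak{o}_{2n+1}$-invariant integrable models}, Theor. Math. Phys. {\bf206} (2021) 19.
\bibitem{LPR1} A.~Liashyk, S.~Pakuliak, E.~Ragoucy, {\it Scalar products and norm of Bethe vectors in $\mathfrak{o}_{2n+1}$ invariant integrable models}, arXiv:2503.01578.
\bibitem{LPR2} A.~Liashyk, S.~Pakuliak, E.~Ragoucy, {\it Bethe vectors in quantum integrable models with classical symmetries}, arXiv:2601.00713.
\bibitem{LR} E.~H.~Lieb, D.~W.~Robinson, {\it The finite group velocity of quantum spin systems}, Commun. Math. Phys. {\bf28} (1972) 251.
\bibitem{WH} Z.~Wang, K.~R.~A.~Hazzard, {\it Tightening the Lieb--Robinson bound in locally interacting systems}, arXiv:1908.03997.
\bibitem{CLY} C.-F.~Chen, A.~Lucas, C.~Yin, {\it Speed limits and locality in many-body quantum dynamics}, arXiv:2303.07386.
\bibitem{DLY} D.~Damanik, M.~Lukic, W.~Yessen, Commun. Math. Phys. {\bf337} (2015) 1535.
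\bibitem{BEL} L.~Bonnes, F.~H.~L.~Essler, A.~M.~L\"auchli, {\it ``Light-cone'' dynamics after quantum quenches in spin chains}, arXiv:1404.4062.
\bibitem{GHKV} S.~Gopalakrishnan, D.~A.~Huse, V.~Khemani, R.~Vasseur, {\it Hydrodynamics of operator spreading and quasiparticle diffusion in interacting integrable systems}, arXiv:1809.02126.
\bibitem{KHN} V.~Khemani, D.~A.~Huse, A.~Nahum, {\it Velocity-dependent Lyapunov exponents in many-body quantum, semi-classical, and classical chaos}, arXiv:1803.05902.
\bibitem{DdV} C.~Destri, H.~J.~de Vega, Nucl. Phys. B {\bf290} (1987) 363.
\bibitem{MTV} E.~Mukhin, V.~Tarasov, A.~Varchenko, {\it Reality property of discrete Wronski map with imaginary step}, Lett. Math. Phys. {\bf100} (2012) 151.
\bibitem{IMP} E.~Ilievski, M.~Medenjak, T.~Prosen, Phys. Rev. Lett. {\bf115} (2015) 120601.
\bibitem{KW} D.~Kretschmann, R.~F.~Werner, {\it Quantum channels with memory}, Phys. Rev. A {\bf72} (2005) 062323.
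\bibitem{LC} G.~H.~Low, I.~L.~Chuang, Phys. Rev. Lett. {\bf118} (2017) 010501.
\bibitem{KP} A.~Kl\"umper, P.~A.~Pearce, Physica A {\bf183} (1992) 304.
\bibitem{KRS} P.~P.~Kulish, N.~Yu.~Reshetikhin, E.~K.~Sklyanin, {\it Yang--Baxter equation and representation theory: I}, Lett. Math. Phys. {\bf5} (1981) 393.
\bibitem{dCP} J.~des Cloizeaux, J.~J.~Pearson, Phys. Rev. {\bf128} (1962) 2131.
\bibitem{Yang} C.~N.~Yang, Phys. Rev. Lett. {\bf19} (1967) 1312.
\bibitem{KR} A.~N.~Kirillov, N.~Yu.~Reshetikhin, J. Phys. A {\bf20} (1987) 1565.
\bibitem{KNS} A.~Kuniba, T.~Nakanishi, J.~Suzuki, {\it $T$-systems and $Y$-systems in integrable systems}, J. Phys. A {\bf44} (2011) 103001.
\end{thebibliography}

\end{document}
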